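\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[authoryear,round]{natbib}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\op}{\mathrm{op}}
\newcommand{\hs}{\widehat\sigma}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\cov}{Cov}
\DeclareMathOperator{\tr}{Tr}

\title{Standard Error Estimation by Resampling\\ in the Proportional Regime}
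\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper develops a resampling estimator of standard errors that remains valid when the dimension is proportional to the sample size. In this regime the bootstrap and the jackknife are inconsistent even for least squares, and the known repairs rely on a model for the design or for the response. We recompute the statistic on overlapping subsamples and combine the mean squared differences with fixed weights that solve a triangular system. The result is nearly unbiased for the subsample variance of every symmetric statistic. If the sensitivity curve of the statistic changes little when a small fraction of the data is altered, we prove that the estimator is consistent for the full-sample variance and that the statistic is asymptotically normal. Asymptotic linearity is not required. By correcting fitted values with dual iterates, we verify this condition for smooth M-estimators and finite optimization trajectories under sub-Gaussian designs with dependent coordinates, with no model for the response. We also verify it for linear spectral statistics. One consequence is an asymptotically exact confidence interval for any contrast in heteroskedastic robust regression, at every ratio \(p/n<1\).
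\end{abstract}

\section{Introduction}

This paper concerns standard errors for statistics computed from \(n\) observations in dimension \(p\), when \(p/n\) does not vanish. Examples include a coefficient of a robust regression, a prediction made by early-stopped gradient descent, and a smooth function of the eigenvalues of a sample covariance matrix. In fixed dimension, resampling handles all of these in the same way. The user recomputes the statistic on perturbed data sets and needs no formula for its variance.

Classical resampling methods lose this property in proportional dimension. The residual bootstrap fails for least squares \citep{bickel1983}. \citet{elkaroui2018boot} showed that the pairs bootstrap and the jackknife fail as well. For least squares with Gaussian design, the jackknife inflates the variance by the factor \(1/(1-p/n)\). Similar failures occur in regularized regression \citep{clarte2024} and for spectral statistics \citep{elkaroui2019}. The theory of the delete-\(d\) jackknife \citep{shao1989} requires asymptotic linearity, which these statistics lack, and small subsamples \citep{politis1994} change the ratio \(p/n\). El Karoui and Purdom proposed corrections, but these depend on the distribution of the data. They left open whether a resampling method can be valid in this regime without such knowledge.

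Later work has obtained valid inference one model at a time. For least squares with a correctly specified mean, \citet{cattaneo2018} and \citet{kline2020} allow heteroskedastic noise. For nonlinear estimators and for iterates, observable variance formulas are available under Gaussian designs \citep{bellec2023,bellec2024,bellec2025,bellec2026}, and \citet{zhao2022} propose a resized parametric bootstrap. Bootstraps for linear spectral statistics assume independent components \citep{lopes2019}, an elliptical model \citep{wang2023}, or a representative subset of coordinates \citep{dette2024}. Central limit theorems for M-estimators hold beyond Gaussian designs \citep{lei2018,louart2026}, but a confidence interval also needs an estimate of the variance. In a related direction, \citet{fava2026} develops inference for nonregular cross-fitted averages. To our knowledge, no earlier method is proved to give consistent standard errors for nonlinear M-estimators in proportional dimension when neither the design nor the response follows a model.

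We draw on the work of \citet{tan2026} on a different question, the estimation of prediction risk along primal--dual trajectories. They show that, under a Gaussian design, an in-sample fitted value differs from its leave-one-out counterpart by a weighted sum of the dual iterates of that observation. The weights are contractions of the derivative of the trajectory. They are unobservable, and are recovered from an observable triangular system. We use their correction, extended to general designs, to compute the effect of one observation on the estimator. This effect stays random in the limit, which is why the jackknife fails. However, it depends on the other observations only through contractions that barely move when a small fraction of the data is replaced. We show that this property is enough for inference. Our estimator resembles theirs in one respect: it reaches an unobservable quantity through a triangular system of observable ones.

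To preview the estimator, shuffle the data and cut it into \(m+L\) blocks of equal size. Let \(F_l\) be the statistic computed from blocks \(l+1,\ldots,l+m\), and let \(\widehat\Gamma_l\) be the average of \((F_0-F_l)^2/2\) over many shuffles. The variance corresponds to the lag \(l=m\), at which the two subsamples are disjoint. Only the lags \(l\le L\ll m\) are available. We estimate the variance by
\[
\hs^2=\sum_{l=1}^L c_l\,\widehat\Gamma_l ,
\]
where the weights \(c_l\) depend on \((m,L)\) alone.

We make three contributions. First, \(\hs^2\) has relative bias at most \(2e^{-2L/\sqrt m}\) for the subsample variance of every symmetric statistic. Second, under a moment and continuity condition on the sensitivity curve, \(\hs^2\) is consistent for the full-sample variance and the Wald interval is asymptotically exact. Third, this condition holds for smooth M-estimators, for finite trajectories of first-order and primal--dual methods, and for linear spectral statistics. For smooth losses, this answers the question of El Karoui and Purdom in the affirmative.

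Several other ingredients are borrowed. The analysis of jackknife bias through the Hoeffding decomposition is due to \citet{efron1981}, and higher-order corrections were studied by \citet{houdre1997}. Unbiased variance estimation from disjoint subsamples, and linear extrapolation from that case, appear in \citet{wang2014} and \citet{wang2015}. Our weights are the Chebyshev weights of approximate inclusion--exclusion \citep{linial1990}. That normality follows from concentration of inner products of discrete derivatives is the principle of \citet{chatterjee2008}. Leave-one-out expansions for M-estimators were developed by \citet{elkaroui2018}, and \citet{louart2026} uses a second-order expansion of this type.

Section~\ref{sec:setting} sets up the statistics of interest. Section~\ref{sec:main} defines the estimator and states the results, and Section~\ref{sec:discussion} discusses their limits. All proofs are in the Supplementary Material.

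\section{Symmetric Statistics and General Estimating Equations}
\label{sec:setting}

For each \(n\), let \(Z_1,Z_2,\ldots\) be i.i.d.\ with law \(P=P_n\) on a standard Borel space. We observe \(Z_1,\ldots,Z_n\). A \emph{sample} is a finite multiset \(S\). We write \(Z_I\) for the sample indexed by \(I\), \([N]=\{1,\ldots,N\}\), and \(S+z\) for \(S\) with the point \(z\) added. The distance \(d(S,S')\) is the size of the symmetric difference of \(S\) and \(S'\).

A \emph{symmetric statistic} is a measurable real function \(F=F_n\) of a sample. We take it to be square integrable and scaled to have fluctuations of order one. On a subsample, all normalizations and tuning parameters keep their full-sample values. Set
\[
\sigma_N^2=\var F(Z_{[N]}).
\]
The target is \(\sigma_n^2\). The centered version of Tukey's sensitivity curve is
\begin{equation}
\label{eq:xi}
\xi(z;S)=\sqrt n\,\Bigl\{F(S+z)-\int F(S+z')\,P(dz')\Bigr\}.
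\end{equation}

\subsection{General estimating equation}

In regression, \(z=(x,y)\) with \(x\in\R^p\). Fix an integer \(T\), and give \(\R^{p\times T}\) the Frobenius inner product and norm. We consider matrices \(B=[b^1,\ldots,b^T]\) that solve
\begin{equation}
\label{eq:general}
\boxed{\;
\cE_S(B):=\Lambda(B)+\frac1n\sum_{(x_j,y_j)\in S}x_j\,\phi(B^\top x_j,y_j)^\top=0 .\;}
\end{equation}
Here \(\Lambda\) is a deterministic linear operator on \(\R^{p\times T}\), and \(\phi(\cdot,y)\) maps \(\R^T\) to \(\R^T\). The entries of \(B^\top x_j\) are the fitted values of observation \(j\). The entries of \(u_j=\phi(B^\top x_j,y_j)\) are its \emph{dual iterates}.

Let \(B(S)\) be the solution of \eqref{eq:general}. To keep all moments finite, we set \(B(S)=0\) if there is no unique solution or if its norm exceeds \(n\). Under our assumptions this happens with probability smaller than any power of \(n\). The statistic is
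\begin{equation}
\label{eq:F}
F(S)=\sqrt n\;h(B(S))
\end{equation}
for a smooth function \(h\), such as a contrast \(h(B)=v^\top b^T\) of the last column.

\subsection{Examples of \(\Lambda\) and \(\phi\)}

Table~\ref{tab:examples} lists three instances. Momentum methods and the Chambolle--Pock algorithm with a ridge penalty also have this form. The same holds for any recursion of the type in \citet{tan2026} whose dual maps act observation by observation and whose primal maps are linear and invertible in the newest gradient. For such recursions \(\Lambda\) is block lower triangular, meaning that column \(t\) of \(\Lambda(B)\) depends only on \(b^1,\ldots,b^t\). The Jacobian of \(\phi\) is then strictly lower triangular.

\begin{table}[ht]
\centering
\caption{Instances of \eqref{eq:general}. In the last row, \(b^0=0\), \(s_0=0\), and \(\tau\) is the step size.}
\label{tab:examples}
\begin{tabular}{l|l|l}
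\hline
Method & Column \(t\) of \(\Lambda(B)\) & \(\phi_t(s,y)\)\\
\hline\hline
M-estimator with loss \(\rho\) \((T=1)\) & \(0\) & \(-\rho'(y-s)\)\\
Loss \(\ell\) with ridge penalty \((T=1)\) & \(\lambda b^1\) & \(\partial_2\ell(y,s)\)\\
Gradient descent on \(\ell\) & \((b^t-b^{t-1})/\tau\) & \(\partial_2\ell(y,s_{t-1})\)\\
\hline
\end{tabular}
\end{table}

\section{Variance Estimation for General Statistics}
\label{sec:main}

We begin with the condition under which consistency is proved. We then construct the estimator, state its guarantees, and verify the condition for regression and for spectral statistics. For a constant \(\delta_0\in(0,1/2)\), call a sample size \(N\) \emph{admissible} if \((1-\delta_0)n\le N<n\).

\begin{assumption}[Robust sensitivity]
\label{as:robust}
There are constants \(\delta_0\), \(\zeta\ge1\), \(\beta\in(0,1/2]\) and a measurable function \(\Xi\) with values in \([0,\infty]\) such that \(\E\,\Xi(Z_{[N]})^6\le\zeta\) for all admissible \(N\), and
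\[
\|\xi(\cdot;S)\|_{L^6(P)}\le\Xi(S),\qquad
\|\xi(\cdot;S)-\xi(\cdot;S')\|_{L^2(P)}\le\{\Xi(S)+\Xi(S')\}\Bigl(\frac{d(S,S')}{n}\Bigr)^{\beta}
\]
for all samples \(S,S'\) of admissible sizes.
\end{assumption}

The second inequality is a robustness property in the spirit of \citet{hampel1971}, imposed on the sensitivity curve. In classical theory, \(\xi(\cdot;S)\) converges to a deterministic influence function. Here two independent samples may have very different sensitivity curves.

\begin{remark}
The moment bound alone would not suffice for any estimator. It holds for \(F(S)=n^{-1/2}|\sum_{z\in S}z|\) with \(P=N(\theta,1)\). The variance of this statistic differs by a constant between \(\theta=0\) and \(\theta=n^{-1/2}\), and these two models are contiguous.
\end{remark}

\subsection{High-level construction of the triangular system}
\label{sec:construction}

Choose integers \(m\ge3\) and \(1\le L<m\) with \(m+L\le n\). Put \(g=\lfloor n/(m+L)\rfloor\) and \(N=mg\). View a sample of size \(N\) as \(m\) independent blocks of \(g\) points. Let \(w_k\ge0\) be the total variance of the terms of the Hoeffding decomposition of \(F\) that involve exactly \(k\) blocks, so that \(\sigma_N^2=\sum_{k=1}^mw_k\).

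If two such samples \(S,S'\) share \(m-l\) blocks, their covariance comes from the terms supported on the shared blocks. By symmetry, these carry the fraction \(\binom{m-l}{k}/\binom mk=\binom{m-k}{l}/\binom ml\) of \(w_k\). Hence
\begin{equation}
\label{eq:variogram}
\Gamma_l:=\tfrac12\E\{F(S)-F(S')\}^2=\sum_{k=1}^m w_k\Bigl\{1-\binom{m-k}{l}\Big/\binom ml\Bigr\}.
\end{equation}
The jackknife estimates \(m\Gamma_1=\sum_kkw_k\), so it is too large whenever terms of order \(k\ge2\) matter. The factor in braces is a polynomial in \(k\) of degree exactly \(l\). The observable lags \(1,\ldots,L\) therefore give access to \(\sum_kw_kq(k)\) for every polynomial \(q\) of degree at most \(L\) with \(q(0)=0\). We choose \(q\) close to one on \(\{1,\ldots,m\}\).

Let \(\mathsf C_L\) be the Chebyshev polynomial of the first kind, and set
\[
\Pi(j)=\mathsf C_L\Bigl(\frac{2j}{m-1}-1\Bigr)\Big/\mathsf C_L\Bigl(\frac{m+1}{m-1}\Bigr).
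\]
The weights \(c_0,\ldots,c_L\) solve the triangular system
\begin{equation}
\label{eq:triangular}
\sum_{l=0}^{j}c_l\binom jl\Big/\binom ml=\Pi(j),\qquad j=0,\ldots,L.
\end{equation}

\subsection{The resampling estimator and its bias}

\begin{definition}
Draw \(M\) independent uniform permutations \(\pi_1,\ldots,\pi_M\) of \([n]\), independently of the data. Let \(I_l^r=\{\pi_r(lg+1),\ldots,\pi_r(lg+N)\}\) for \(0\le l\le L\). Define
\[
\widehat\Gamma_l=\frac1{2M}\sum_{r=1}^M\bigl\{F(Z_{I_0^r})-F(Z_{I_l^r})\bigr\}^2,
\qquad
\hs^2=\sum_{l=1}^Lc_l\widehat\Gamma_l,
\qquad
\hs_+=\max(\hs^2,0)^{1/2}.
\]
\end{definition}

The first result does not use Assumption~\ref{as:robust}.

\begin{theorem}
\label{thm:bias}
\textup{(i)} For every \(P\) and every square-integrable symmetric statistic,
\[
|\E\hs^2-\sigma_N^2|\le2e^{-2L/\sqrt m}\,\sigma_N^2 .
\]
\textup{(ii)} Let \(N<n\). Consider any estimator \(\sum_{I,I'}c_{I,I'}\{F(Z_I)-F(Z_{I'})\}^2\), where \(I,I'\) range over \(N\)-subsets of \([n]\) and the coefficients do not depend on \((F,P)\). If its bias is at most \(\sigma_N^2/3\) in absolute value for all \((F,P)\), then \(n-N\ge c\sqrt N\) for an absolute constant \(c>0\).
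\end{theorem}

With blocks of one point, so that \(m=N\) and \(L=n-N\), the bound in (i) is \(2\exp\{-2(n-N)/\sqrt N\}\sigma_N^2\). Thus the number of spare observations needed to make the bias of such an estimator uniformly small is of exact order \(\sqrt N\). The unbiased estimator based on disjoint subsamples needs \(N\) spare observations.

\subsection{Consistency and confidence intervals}

\begin{theorem}
\label{thm:main}
Under Assumption~\ref{as:robust}, there is a constant \(C=C(\zeta,\beta)\) with the following properties, provided \(N-1\) is admissible. For all real \(t\),
\begin{equation}
\label{eq:clt}
\Bigl|\E e^{\mathrm it\{F(Z_{[n]})-\E F(Z_{[n]})\}}-e^{-t^2\sigma_n^2/2}\Bigr|\le C(t^2+|t|^3)\,n^{-\beta/12}.
\end{equation}
Moreover, \(\sigma_n\le C\) and
\begin{equation}
\label{eq:consistency}
\E|\hs^2-\sigma_n^2|\le C\Bigl\{e^{-2L/\sqrt m}+\Bigl(\frac Lm+\frac mn\Bigr)^{\beta}+8^L\bigl(n^{-\beta/24}+M^{-1/2}\bigr)\Bigr\}.
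\end{equation}
\end{theorem}

The three terms in \eqref{eq:consistency} come from the extrapolation, from the change of sample size, and from sampling noise. All three vanish under the rule
\begin{equation}
\label{eq:tuning}
L\to\infty,\qquad L=o(\log n),\qquad m=\lceil L^{3/2}\rceil,\qquad 100^L\le M\le n .
\end{equation}
This rule involves no feature of \(F\) or \(P\). It allows the number of refits to be \(n^{o(1)}\). Write \(z_{\alpha/2}\) for the upper \(\alpha/2\) quantile of \(N(0,1)\).

\begin{corollary}[Wald intervals]
\label{cor:wald}
Under Assumption~\ref{as:robust} and \eqref{eq:tuning}, \(\E|\hs^2-\sigma_n^2|\to0\). If also \(\liminf\sigma_n>0\), then
\[
\P\bigl(|F(Z_{[n]})-\E F(Z_{[n]})|\le z_{\alpha/2}\,\hs_+\bigr)\to1-\alpha .
\]
\end{corollary}

Appendix~\ref{app:main} proves Theorems~\ref{thm:bias} and~\ref{thm:main} and Corollary~\ref{cor:wald}.

\subsection{M-estimators and iterative algorithms}

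We now turn to the statistic \eqref{eq:F}. The symbol \(|\cdot|\) denotes the Euclidean norm of arrays whose size depends only on \(T\).

\begin{assumption}
\label{as:design}
We have \(p\le\zeta n\), and \(\E\exp\{(v^\top x)^2/\zeta^2\}\le2\) for all unit vectors \(v\).
\end{assumption}

\begin{assumption}
\label{as:smooth}
For every \(y\), the map \(\phi(\cdot,y)\) is \(C^3\), and its derivatives of orders one to three are bounded by \(\zeta\). Also \(\E\exp\{|\phi(0,y)|/\zeta\}\le2\). The function \(h\) is \(C^3\), \(\|\nabla h(0)\|\le\zeta\), and its second and third derivatives have operator norm at most \(\zeta\).
\end{assumption}

\begin{assumption}
\label{as:algorithm}
One of the following holds.
\begin{enumerate}
\item[(a)] \emph{Finite trajectory.} The operator \(\Lambda\) is block lower triangular, \(\|\Lambda^{-1}\|_\op\le\zeta\), and the Jacobian of \(\phi(\cdot,y)\) is strictly lower triangular.
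\item[(b)] \emph{Convex loss with ridge penalty.} We have \(T=1\), \(\phi(\cdot,y)\) is nondecreasing, and \(\Lambda\) is symmetric with \(\Lambda\succeq I/\zeta\).
\item[(c)] \emph{Unpenalized regression.} We have \(T=1\), \(\Lambda=0\), and \(\phi(s,y)=-\rho'(y-s)\) for a fixed \(\rho\) with \(\rho'(0)=0\) and \(\rho''>0\). Further, \(p\le\gamma n\) for a constant \(\gamma\in(0,1)\), \(\E e^{|y|/\zeta}\le2\), and \(\P(|v^\top x|\le t)\le\zeta t\) for all unit \(v\) and all \(t>0\).
\end{enumerate}
\end{assumption}

The coordinates of \(x\) may be dependent, and quadratic forms in \(x\) need not concentrate. Mixtures and elliptical designs with scales bounded above and below are therefore allowed. No model links \(y\) to \(x\). Case (a) allows non-convex losses, case (b) includes ridge logistic regression, and case (c) includes least squares and the pseudo-Huber and log-cosh losses.

\begin{theorem}
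\label{thm:regression}
Under Assumptions~\ref{as:design}--\ref{as:algorithm}, the statistic \eqref{eq:F} satisfies Assumption~\ref{as:robust} with \(\beta=1/8\). The other constants depend only on \((T,\zeta)\), and in case \textup{(c)} also on \((\gamma,\rho)\). Hence Theorem~\ref{thm:main} and Corollary~\ref{cor:wald} apply.
\end{theorem}

The proof, in Appendix~\ref{app:regression}, rests on the fitted-value correction. Let \(\cQ\) be the inverse Jacobian of \eqref{eq:general} at \(B(S)\), with \(p\times p\) blocks \(\cQ_{ts}\). Add an observation \(z=(x,y)\), and let \(u=(u^1,\ldots,u^T)\) be its dual iterates in the enlarged run. Then
\begin{equation}
\label{eq:correction}
x^\top b^t(S+z)\approx x^\top b^t(S)-\sum_{s=1}^tW_{ts}\,u^s,
\qquad W_{ts}=\frac{x^\top\cQ_{ts}\,x}{n}.
\end{equation}
Up to sign and scaling, the weights of \citet{tan2026} are the averages of \(W_{ts}\) over a Gaussian \(x\). We leave the weights unaveraged, which removes the Gaussian assumption. Inserting \eqref{eq:correction} into \(\phi\) gives a closed equation for \(u\) in \(\R^T\). The sensitivity curve then becomes an explicit function of \(y\) and of finitely many linear and quadratic forms in \(x\), whose continuity in \(S\) can be checked directly.

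The normal limit is not restricted to contrasts. For example, \(h(B)=\|b^T-b^*\|^2\) with bounded \(\|b^*\|\) gives Gaussian fluctuations for the estimation error of an iterate. In general the interval covers the mean of the statistic. In the next setting it covers the true parameter.

\begin{corollary}[Heteroskedastic robust regression]
\label{cor:regression}
Let \(y=x^\top b^*+\varepsilon\) with \(b^*\in\R^p\) arbitrary, and let \(\widehat b(S)\) minimize \(\sum_{S}\rho(y_j-x_j^\top b)\) for an even loss \(\rho\). Suppose that \((x,\varepsilon)\) satisfies Assumptions~\ref{as:design}, \ref{as:smooth} and~\ref{as:algorithm}\textup{(c)} in place of \((x,y)\). Suppose that, given \(x\), the noise has a symmetric density with Fisher information at most \(\zeta\). This density may depend on \(x\). For a deterministic unit vector \(v\), compute \(\hs_+\) from \(F(S)=\sqrt n\,v^\top\widehat b(S)\) with the rule \eqref{eq:tuning}. Then
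\[
\P\Bigl(\bigl|v^\top\widehat b(Z_{[n]})-v^\top b^*\bigr|\le z_{\alpha/2}\,\hs_+/\sqrt n\Bigr)\to1-\alpha .
\]
\end{corollary}

This class contains the Gaussian least-squares model in which the bootstrap and the jackknife are known to fail.

\subsection{Beyond regression: linear spectral statistics}

\begin{theorem}
\label{thm:spectral}
Let \(Z=x\in\R^p\) with \(p\le\zeta n\), and let \(\Sigma=\E xx^\top\) satisfy \(\|\Sigma\|_\op\le\zeta\). Assume that
\begin{equation}
\label{eq:quadratic}
\|x^\top Ax-\tr(\Sigma A)\|_{L^6}\le\zeta\|A\|_{\rm F}\qquad\text{for all }A\in\R^{p\times p}.
\end{equation}
Then, for every fixed real \(f\in C_c^\infty(\R)\), the statistic \(F(S)=\tr f(n^{-1}\sum_{x_j\in S}x_jx_j^\top)\) satisfies Assumption~\ref{as:robust} with \(\beta=1/2\).
\end{theorem}

Condition \eqref{eq:quadratic} holds for \(x=\Sigma^{1/2}\tilde x\) when \(\tilde x\) has independent standardized entries with bounded twelfth moments \citep[Lemma~B.26]{bai2010}. It also holds for centered vectors with a bounded Poincar\'e constant. The estimator is the same as in regression and uses no estimate of \(\Sigma\) or of a fourth cumulant. Appendix~\ref{app:spectral} gives the proof.

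\section{Discussion}
\label{sec:discussion}

One resampling rule gives consistent standard errors and asymptotically exact intervals in proportional dimension for smooth M-estimators, finite trajectories and linear spectral statistics. The jackknife fails for these statistics because it counts a Hoeffding term of order \(k\) with weight \(k\). The triangular system \eqref{eq:triangular} restores weight one, up to a vanishing error, for all orders at once.

The results have three limits. First, the bound \eqref{eq:consistency} decays only like a power of \(1/\log n\) at best, and the weights can be large. We have not studied finite-sample performance, and we do not know the optimal rate. Second, Theorem~\ref{thm:regression} needs a smooth loss and a quadratic penalty, so it does not cover least absolute deviations, the exact Huber loss or the Lasso. Third, the intervals describe sampling variability. When the estimator is biased, as in logistic regression, inference on the population parameter also needs a bias correction.

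\begin{thebibliography}{99}
\small
\bibitem[Bai and Silverstein(2010)]{bai2010} Z. Bai and J. W. Silverstein. \emph{Spectral Analysis of Large Dimensional Random Matrices}. Springer, 2nd edition, 2010.
\bibitem[Bellec(2025)]{bellec2025} P. C. Bellec. Observable adjustments in single-index models for regularized M-estimators with bounded \(p/n\). \emph{Ann. Statist.} 53, 2025.
\bibitem[Bellec and Koriyama(2026)]{bellec2026} P. C. Bellec and T. Koriyama. Asymptotics of resampling without replacement in robust and logistic regression. \emph{Bernoulli} 32, 2026.
\bibitem[Bellec and Tan(2024)]{bellec2024} P. C. Bellec and K. Tan. Uncertainty quantification for iterative algorithms in linear models with application to early stopping. arXiv:2404.17856, 2024.
\bibitem[Bellec and Zhang(2023)]{bellec2023} P. C. Bellec and C.-H. Zhang. Debiasing convex regularized estimators and interval estimation in linear models. \emph{Ann. Statist.} 51, 2023.
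\bibitem[Bickel and Freedman(1983)]{bickel1983} P. J. Bickel and D. A. Freedman. Bootstrapping regression models with many parameters. In \emph{A Festschrift for Erich L. Lehmann}, 1983.
\bibitem[Cattaneo et~al.(2018)]{cattaneo2018} M. D. Cattaneo, M. Jansson and W. K. Newey. Inference in linear regression models with many covariates and heteroscedasticity. \emph{J. Amer. Statist. Assoc.} 113, 2018.
\bibitem[Chatterjee(2008)]{chatterjee2008} S. Chatterjee. A new method of normal approximation. \emph{Ann. Probab.} 36, 2008.
\bibitem[Clart\'e et~al.(2024)]{clarte2024} L. Clart\'e, A. Vandenbroucque, G. Dalle, B. Loureiro, F. Krzakala and L. Zdeborov\'a. Analysis of bootstrap and subsampling in high-dimensional regularized regression. \emph{UAI}, 2024.
\bibitem[Davies(1995)]{davies1995} E. B. Davies. \emph{Spectral Theory and Differential Operators}. Cambridge University Press, 1995.
\bibitem[Dette and Rohde(2024)]{dette2024} H. Dette and A. Rohde. Nonparametric bootstrap of high-dimensional sample covariance matrices. Preprint, 2024.
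\bibitem[Efron and Stein(1981)]{efron1981} B. Efron and C. Stein. The jackknife estimate of variance. \emph{Ann. Statist.} 9, 1981.
\bibitem[El~Karoui(2018)]{elkaroui2018} N. El Karoui. On the impact of predictor geometry on the performance on high-dimensional ridge-regularized generalized robust regression estimators. \emph{Probab. Theory Related Fields} 170, 2018.
\bibitem[El~Karoui and Purdom(2018)]{elkaroui2018boot} N. El Karoui and E. Purdom. Can we trust the bootstrap in high-dimensions? The case of linear models. \emph{J. Mach. Learn. Res.} 19, 2018.
\bibitem[El~Karoui and Purdom(2019)]{elkaroui2019} N. El Karoui and E. Purdom. The non-parametric bootstrap and spectral analysis in moderate and high-dimension. \emph{AISTATS}, 2019.
\bibitem[Fava(2026)]{fava2026} B. Fava. Cross-fitting under nonregularity: normality and inference via locality. arXiv:2610.02944, 2026.
\bibitem[Hampel(1971)]{hampel1971} F. R. Hampel. A general qualitative definition of robustness. \emph{Ann. Math. Statist.} 42, 1971.
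\bibitem[Houdr\'e(1997)]{houdre1997} C. Houdr\'e. The iterated jackknife estimate of variance. \emph{Statist. Probab. Lett.} 35, 1997.
\bibitem[Kline et~al.(2020)]{kline2020} P. Kline, R. Saggio and M. S{\o}lvsten. Leave-out estimation of variance components. \emph{Econometrica} 88, 2020.
\bibitem[Lei et~al.(2018)]{lei2018} L. Lei, P. J. Bickel and N. El Karoui. Asymptotics for high dimensional regression M-estimates: fixed design results. \emph{Probab. Theory Related Fields} 172, 2018.
\bibitem[Linial and Nisan(1990)]{linial1990} N. Linial and N. Nisan. Approximate inclusion--exclusion. \emph{Combinatorica} 10, 1990.
\bibitem[Lopes et~al.(2019)]{lopes2019} M. E. Lopes, A. Blandino and A. Aue. Bootstrapping spectral statistics in high dimensions. \emph{Biometrika} 106, 2019.
\bibitem[Louart(2026)]{louart2026} C. Louart. A central limit theorem for regularized M-estimators. arXiv:2608.15034, 2026.
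\bibitem[Nisan and Szegedy(1994)]{nisan1994} N. Nisan and M. Szegedy. On the degree of Boolean functions as real polynomials. \emph{Comput. Complexity} 4, 1994.
\bibitem[Politis and Romano(1994)]{politis1994} D. N. Politis and J. P. Romano. Large sample confidence regions based on subsamples under minimal assumptions. \emph{Ann. Statist.} 22, 1994.
\bibitem[Shao and Wu(1989)]{shao1989} J. Shao and C. F. J. Wu. A general theory for jackknife variance estimation. \emph{Ann. Statist.} 17, 1989.
\bibitem[Talagrand(1995)]{talagrand1995} M. Talagrand. Concentration of measure and isoperimetric inequalities in product spaces. \emph{Publ. Math. IH\'ES} 81, 1995.
\bibitem[Tan and Bellec(2026)]{tan2026} K. Tan and P. C. Bellec. Generalization error estimation for primal--dual algorithms in non-smooth regression. arXiv:2608.13870, 2026.
\bibitem[Wang and Chen(2015)]{wang2015} Q. Wang and S. Chen. A general class of linearly extrapolated variance estimators. \emph{Statist. Probab. Lett.} 98, 2015.
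\bibitem[Wang and Lindsay(2014)]{wang2014} Q. Wang and B. Lindsay. Variance estimation of a general U-statistic with application to cross-validation. \emph{Statist. Sinica} 24, 2014.
\bibitem[Wang and Lopes(2023)]{wang2023} S. Wang and M. E. Lopes. A bootstrap method for spectral statistics in high-dimensional elliptical models. \emph{Electron. J. Stat.} 17, 2023.
\bibitem[Zhao and Cand\`es(2022)]{zhao2022} Q. Zhao and E. J. Cand\`es. An adaptively resized parametric bootstrap for inference in high-dimensional generalized linear models. Preprint, 2022.
\end{thebibliography}

\newpage
\begin{center}{\Large\sc Supplementary Material}\end{center}
\appendix

\noindent\textbf{Appendix roadmap.}
Appendices~\ref{app:strategy} and~\ref{app:main} treat a general statistic. Appendices~\ref{app:regression} and~\ref{app:spectral} verify Assumption~\ref{as:robust} in the two applications.

\begin{center}
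\small
\begin{tabular}{lll}
\hline
\textbf{Appendix}&\textbf{Content}&\textbf{Result}\\
\hline
\ref{app:strategy}&Concentration and the three error terms&Inputs to Appendix~\ref{app:main}\\
\ref{app:main}&Assembly of the bounds&Theorems~\ref{thm:bias}, \ref{thm:main}; Corollary~\ref{cor:wald}\\
\ref{app:regression}&Corrected fitted values and contractions&Theorem~\ref{thm:regression}; Corollary~\ref{cor:regression}\\
\ref{app:spectral}&Resolvent calculation&Theorem~\ref{thm:spectral}\\
\hline
\end{tabular}
\end{center}

\section{Proof strategy and residual bounds}
\label{app:strategy}

\subsection{Error decomposition}

Write \(\hs^2-\sigma_n^2=R_1+R_2+R_3\), where
\[
R_1=\E\hs^2-\sigma_N^2,\qquad R_2=\sigma_N^2-\sigma_n^2,\qquad R_3=\hs^2-\E\hs^2 .
\]
Except in Lemma~\ref{lem:R1}, we work under the hypotheses of Theorem~\ref{thm:main}, and \(C\) depends only on \((\zeta,\beta)\).

\subsection{Preliminary lemmas}

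We use the following inequality \citep[Proposition~2.1.1]{talagrand1995}. If \(\omega\) has \(k\) i.i.d.\ coordinates, \(\mathcal A\) is a measurable set, and \(d_H\) is the Hamming distance, then
\begin{equation}
\label{eq:blowup}
\P\{d_H(\omega,\mathcal A)\ge r\}\le e^{-r^2/k}/\P(\omega\in\mathcal A).
\end{equation}

\begin{lemma}[Concentration of overlaps]
\label{lem:overlap}
Let \(I,I'\) be index sets of admissible sizes, and let \(\vartheta=\langle\xi(\cdot;Z_I),\xi(\cdot;Z_{I'})\rangle_{L^2(P)}\). Then \(\|\vartheta-\E\vartheta\|_{L^2}\le Cn^{-\beta/12}\).
\end{lemma}

\begin{proof}
We have \(|\vartheta|\le\Xi(Z_I)\Xi(Z_{I'})\), so \(\|\vartheta\|_{L^3}\le C\). A median \(\mu\) of \(\vartheta\) thus satisfies \(|\mu|\le C\), and we may assume that \(n\) is large. View \(\vartheta\) as a function of \(\omega=(Z_i)_{i\in I\cup I'}\), which has at most \(2n\) coordinates.

Let \(\tau=n^{\beta/12}\) and \(\Omega=\{\Xi(Z_I)\le\tau,\ \Xi(Z_{I'})\le\tau\}\). Then \(\P(\Omega^c)\le2\zeta n^{-\beta/2}\le1/4\). If \(\omega,\omega'\in\Omega\) differ in at most \(r=n^{3/4}\) coordinates, Assumption~\ref{as:robust} gives
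\[
|\vartheta(\omega)-\vartheta(\omega')|\le4\tau^2(2r/n)^\beta\le Cn^{-\beta/12}.
\]
The sets \(\Omega\cap\{\vartheta\le\mu\}\) and \(\Omega\cap\{\vartheta\ge\mu\}\) each have probability at least \(1/4\). By \eqref{eq:blowup}, \(\omega\) is within distance \(r\) of both, except with probability \(8e^{-\sqrt n/2}\). Hence \(|\vartheta-\mu|\le Cn^{-\beta/12}\) outside an event of probability at most \(Cn^{-\beta/2}\). H\"older's inequality on that event yields
\[
\E(\vartheta-\mu)^2\le Cn^{-\beta/6}+\|\vartheta-\mu\|_{L^3}^2\,(Cn^{-\beta/2})^{1/3}\le Cn^{-\beta/6}.\qedhere
\]
\end{proof}

For a centered random variable \(H\), write \(\kappa_4(H)=\E H^4-3(\E H^2)^2\).

\begin{lemma}[Joint normal approximation]
\label{lem:normal}
Let \(I_1,\ldots,I_4\subset[n]\) with each \(|I_k|-1\) admissible, let \(|\lambda_k|\le1\), and set \(H=\sum_{k=1}^4\lambda_k\{F(Z_{I_k})-\E F(Z_{I_k})\}\). Then \(\|H\|_{L^4}\le C\), \(|\kappa_4(H)|\le Cn^{-\beta/12}\), and
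\[
|\E e^{\mathrm itH}-e^{-t^2\E H^2/2}|\le C(t^2+|t|^3)n^{-\beta/12}.
\]
\end{lemma}

\begin{proof}
Let \(\mathcal F_i=\sigma(Z_1,\ldots,Z_i)\), \(H_i=\E[H\mid\mathcal F_i]\) and \(D_i=H_i-H_{i-1}\). By \eqref{eq:xi},
\begin{equation}
\label{eq:increment}
D_i=n^{-1/2}\sum_{k:\,i\in I_k}\lambda_k\,\E[\xi(Z_i;Z_{I_k\setminus\{i\}})\mid\mathcal F_i],
\qquad\text{so}\qquad\|D_i\|_{L^6}\le Cn^{-1/2}.
\end{equation}
Burkholder's inequality gives \(\|H_i\|_{L^4}\le C\).

Let \(V_i=\E[D_i^2\mid\mathcal F_{i-1}]\) and \(v_i=\E V_i\le C/n\). Let \(Z'\) agree with \(Z\) before index \(i\) and be an independent copy from index \(i\) on. Then
\[
V_i=\frac1n\sum_{k,k':\,i\in I_k\cap I_{k'}}\lambda_k\lambda_{k'}\,
\E\bigl[\langle\xi(\cdot;Z_{I_k\setminus\{i\}}),\xi(\cdot;Z'_{I_{k'}\setminus\{i\}})\rangle_{L^2(P)}\bigm|\mathcal F_{i-1}\bigr].
\]
Each inner product is an overlap as in Lemma~\ref{lem:overlap}. By Jensen's inequality, \(\|V_i-v_i\|_{L^2}\le Cn^{-1-\beta/12}\).

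A Taylor expansion, together with \(|e^{-s}-1+s|\le s^{3/2}\) for \(s\ge0\), now gives
\[
\bigl|\E e^{\mathrm itH_i}-e^{-t^2v_i/2}\,\E e^{\mathrm itH_{i-1}}\bigr|\le Ct^2n^{-1-\beta/12}+C|t|^3n^{-3/2}.
\]
Iterating over \(i\le n\) and using \(\sum_iv_i=\E H^2\) proves the last claim. Expanding the fourth power gives
\[
\kappa_4(H_i)-\kappa_4(H_{i-1})=6\E[H_{i-1}^2(V_i-v_i)]+4\E[H_{i-1}D_i^3]+\E D_i^4-3v_i^2 .
\]
The right side is at most \(Cn^{-1-\beta/12}\) in absolute value. Summing over \(i\) bounds \(\kappa_4(H)\).
\end{proof}

\subsection{Control of \(R_1\)}

\begin{lemma}
\label{lem:R1}
For every square-integrable symmetric statistic, \(|R_1|\le2e^{-2L/\sqrt m}\sigma_N^2\). Moreover, \(\sum_{l=0}^L|c_l|\le8^L\).
\end{lemma}

\begin{proof}
The polynomials \(j\mapsto\sum_{l=0}^Lc_l\binom jl/\binom ml\) and \(\Pi\) have degree at most \(L\). By \eqref{eq:triangular} they agree at \(L+1\) points, so they are equal. At \(j=m\) this gives \(\sum_{l=0}^Lc_l=\Pi(m)=1\). The windows \(I_0^r\) and \(I_l^r\) share \(m-l\) blocks, so \(\E\widehat\Gamma_l=\Gamma_l\). Since \(\Gamma_0=0\), \eqref{eq:variogram} gives
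\[
\E\hs^2=\sum_{k=1}^mw_k\{1-\Pi(m-k)\}.
\]
For \(0\le j\le m-1\), the numerator of \(\Pi(j)\) lies in \([-1,1]\). For the denominator we use \(\mathsf C_L(s)\ge\frac12(s+\sqrt{s^2-1})^L\), valid for \(s\ge1\), to get
\[
\mathsf C_L\Bigl(\frac{m+1}{m-1}\Bigr)\ge\frac12\Bigl(\frac{\sqrt m+1}{\sqrt m-1}\Bigr)^L\ge\frac12e^{2L/\sqrt m}.
\]
As \(w_k\ge0\) and \(\sum_kw_k=\sigma_N^2\), the first claim follows.

By Newton's interpolation formula, \(c_l/\binom ml\) is the \(l\)th forward difference of \(\Pi\) at zero. It therefore equals \(\Pi^{(l)}(\theta)\) for some \(\theta\in[0,l]\subset[0,m-1]\). We have \(|\mathsf C_L^{(l)}|\le\mathsf C_L^{(l)}(1)\) on \([-1,1]\), the denominator of \(\Pi\) is at least one, and \(2m/(m-1)\le3\). Thus
\[
\sum_{l=0}^L|c_l|\le\sum_{l=0}^L\frac{m^l}{l!}\Bigl(\frac2{m-1}\Bigr)^l\mathsf C_L^{(l)}(1)\le\sum_{l=0}^L\frac{3^l}{l!}\mathsf C_L^{(l)}(1)=\mathsf C_L(4)\le8^L.\qedhere
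\]
\end{proof}

\subsection{Control of \(R_2\)}

\begin{lemma}
\label{lem:R2}
We have \(|R_2|\le C(L/m+m/n)^\beta\).
\end{lemma}

\begin{proof}
Let \(\delta=1-N/n\), so that \(\delta\le L/m+m/n\). Apply the Efron--Stein inequality to \(F(Z_{[n]})-F(Z_{[N]})\), separating the indices above \(N\) from the others. This gives
\[
\var\{F(Z_{[n]})-F(Z_{[N]})\}\le\delta\,\E\|\xi(\cdot;Z_{[n-1]})\|^2_{L^2(P)}+\E\|\xi(\cdot;Z_{[n-1]})-\xi(\cdot;Z_{[N-1]})\|^2_{L^2(P)}.
\]
By Assumption~\ref{as:robust}, the right side is at most \(C\delta^{2\beta}\). Hence \(|\sigma_n-\sigma_N|\le C\delta^\beta\). Finally, \(\sigma_n+\sigma_N\le C\) by Lemma~\ref{lem:normal}.
\end{proof}

\subsection{Control of \(R_3\)}

The squared differences in \(\widehat\Gamma_l\) are all computed from the same data. We show that they are nevertheless almost uncorrelated.

\begin{lemma}
\label{lem:R3}
We have \(\E|R_3|\le C\,8^L(n^{-\beta/24}+M^{-1/2})\).
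\end{lemma}

\begin{proof}
Fix \(l\), and let \(G_r=F(Z_{I_0^r})-F(Z_{I_l^r})\). A subscript \(\pi\) denotes conditioning on the permutations. The conditional law of each \(G_r\) is centered and does not depend on \(\pi\). By Lemma~\ref{lem:normal}, \(\E G_r^4\le C\). Therefore
\[
\var\widehat\Gamma_l\le C/M+\E|\cov_\pi(G_1^2,G_2^2)|.
\]
With \(\kappa_4\) computed conditionally on \(\pi\), polarization gives
\[
12\{\cov_\pi(G_1^2,G_2^2)-2(\E_\pi G_1G_2)^2\}=\kappa_4(G_1+G_2)+\kappa_4(G_1-G_2)-2\kappa_4(G_1)-2\kappa_4(G_2).
\]
By Lemma~\ref{lem:normal}, the right side is at most \(Cn^{-\beta/12}\) in absolute value.

It remains to bound \(\E_\pi G_1G_2\). If two index sets of size \(N\) share \(s\) points, the corresponding values of \(F\) have covariance \(\chi(s)=\var\E[F(Z_{[N]})\mid\mathcal F_s]\). By \eqref{eq:increment}, \(0\le\chi(s)-\chi(s-1)\le C/n\). With \(s_{ab}=|I_a^1\cap I_b^2|\),
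\[
|\E_\pi G_1G_2|=|\chi(s_{00})-\chi(s_{0l})-\chi(s_{l0})+\chi(s_{ll})|\le\frac Cn\bigl(|s_{00}-s_{0l}|+|s_{l0}-s_{ll}|\bigr).
\]
Each \(s_{ab}\) is hypergeometric with mean \(N^2/n\) and variance at most \(n\). Hence \(\E(\E_\pi G_1G_2)^2\le C/n\), and \(\var\widehat\Gamma_l\le C(M^{-1}+n^{-\beta/12})\). The claim follows from \(\sum_l|c_l|\le8^L\).
\end{proof}

\section{Proofs of the main theorems}
\label{app:main}

\begin{proof}[Proof of Theorem~\ref{thm:bias}]
Part (i) is Lemma~\ref{lem:R1}. For (ii), use \eqref{eq:variogram} with blocks of one point. Two \(N\)-subsets of \([n]\) satisfy \(|I\setminus I'|\le n-N\). The estimator therefore has mean \(\sum_kw_kq(k)\), where \(q\) is a fixed polynomial of degree at most \(n-N\) with \(q(0)=0\).

Let the data be uniform signs and let \(F\) be the elementary symmetric polynomial of degree \(k\). Then only \(w_k\) is nonzero. It follows that \(|q(k)-1|\le1/3\) for \(k=1,\ldots,N\). By \citet{nisan1994}, a real polynomial with this property and \(q(0)=0\) has degree at least \(c\sqrt N\).
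\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Lemma~\ref{lem:normal} with a single index set gives \eqref{eq:clt} and \(\sigma_n,\sigma_N\le C\). Adding the bounds of Lemmas~\ref{lem:R1}--\ref{lem:R3} gives \eqref{eq:consistency}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:wald}]
Under \eqref{eq:tuning}, \(L/\sqrt m\to\infty\), \(L/m+m/n\to0\), \(8^L=n^{o(1)}\) and \(8^LM^{-1/2}\le(4/5)^L\). So \(N-1\) is eventually admissible and the right side of \eqref{eq:consistency} vanishes. If \(\liminf\sigma_n>0\), then \(\hs_+/\sigma_n\to1\) in probability. By \eqref{eq:clt}, the standardized statistic converges in law to \(N(0,1)\). Slutsky's lemma gives the coverage.
\end{proof}

\section{Corrected fitted values and derivative contractions}
\label{app:regression}

Assumptions~\ref{as:design}--\ref{as:algorithm} are in force, and constants depend on the quantities listed in Theorem~\ref{thm:regression}. Define the uncentered sensitivity
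\[
\eta(z;S)=n\{h(B(S+z))-h(B(S))\},\qquad\text{so that}\qquad \xi=\eta-\textstyle\int\eta\,dP .
\]
Since \(\|B(S)\|\le n\), we always have \(|\eta|\le Cn^3\). We may therefore assume that \(n\) is large. An event has \emph{overwhelming probability} if it fails with probability at most \(C_Dn^{-D}\) for every \(D\).

\subsection{Regular samples}

Given constants \(r,\kappa\ge1\), call a sample \(S\) \emph{regular} if the following hold.
\begin{enumerate}
\item[(S1)] \(\|\sum_{S}x_jx_j^\top\|_\op\le\kappa n\).
\item[(S2)] Equation \eqref{eq:general} has a unique solution, and its norm is at most \(r\).
\item[(S3)] If \(S_0\subset S\), \(|S\setminus S_0|\le n/\kappa\), and \(\|B\|,\|B'\|\le r+1\), then \(\|B-B'\|\le\kappa\|\cE_{S_0}(B)-\cE_{S_0}(B')\|\).
\end{enumerate}
We will use three consequences of (S1) repeatedly. For \(v_j\in\R^T\) and \(E\in\R^{p\times T}\),
\begin{equation}
\label{eq:op}
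\|x_j\|\le C\sqrt n,\qquad
\Bigl\|\frac1n\sum_jx_jv_j^\top\Bigr\|^2\le\frac Cn\sum_j|v_j|^2,\qquad
\frac1n\sum_j|E^\top x_j|^2\le C\|E\|^2 .
\end{equation}

\begin{lemma}
\label{lem:regular}
There are constants \(\delta_0,r,\kappa\) such that \(Z_{[N]}\) is regular with overwhelming probability, uniformly over \((1-2\delta_0)n\le N\le n\).
\end{lemma}

\begin{proof}
Take \(\delta_0=1/4\) in cases (a) and (b), and \(\delta_0=(1-\gamma)/4\) in case (c). Let \(X\) be the \(N\times p\) design matrix. For a unit vector \(v\), \(\P(\|Xv\|^2>t)\le2^Ne^{-t/\zeta^2}\). A union bound over a \(1/2\)-net of the sphere gives \(\|X\|_\op\le C_0\sqrt N\) with overwhelming probability. By Rosenthal's inequality, \(N^{-1}\sum_j|\phi(0,y_j)|^2\le C\) with overwhelming probability, and in case (c) also \(N^{-1}\sum_jy_j^2\le C\). We work on these events. Then (S1) holds and \(\|\cE_S(0)\|\le C\).

For \(S_0\subset S\), write \(\cE_{S_0}(B)-\cE_{S_0}(B')=(\Lambda+\mathcal N)(B-B')\). Here \(\mathcal N\) is the average over the segment \([B',B]\) of the derivative of the sum in \eqref{eq:general}, and \(\|\mathcal N\|_\op\le C\). In case (a), \(\mathcal N\) is strictly block lower triangular, so
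\[
(\Lambda+\mathcal N)^{-1}=\sum_{k<T}(-\Lambda^{-1}\mathcal N)^k\Lambda^{-1}
\]
is bounded. In case (b), \(\Lambda+\mathcal N\succeq I/\zeta\). In both cases the inequality in (S3) holds for all \(B,B'\). A solution exists, by forward substitution in (a) and by strong convexity in (b). Taking \(B'=0\) gives (S2).

In case (c), the small-ball condition gives \(\E e^{-|v^\top x|/s}\le\zeta s\) for unit \(v\) and \(s\in(0,1)\). Hence \(\P(\|Xv\|_1\le2sN)\le(e^2\zeta s)^N\). An \((s/C_0)\)-net of the sphere has at most \((3C_0/s)^p\) points, and \(N-p\ge(1-\gamma)n/2\). For a small constant \(s\), a union bound shows that, with overwhelming probability,
\[
\|Xv\|_1\ge sN\|v\|\qquad\text{for all }v .
\]
Put \(\theta=(s/2C_0)^2\). Any \(\theta N\) rows contribute at most \(\sqrt\theta\,C_0N\|v\|=sN\|v\|/2\) to \(\|Xv\|_1\). By Cauchy--Schwarz,
\begin{equation}
\label{eq:restricted}
\sum_{j\in J}x_jx_j^\top\succeq\frac{s^2N}{4}I\qquad\text{whenever }|[N]\setminus J|\le\theta N .
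\end{equation}

The assumptions on \(\rho\) imply \(c|t|-C\le\rho(t)-\rho(0)\le Ct^2\) for some \(c>0\). The objective \(\sum_j\rho(y_j-x_j^\top b)\) is thus coercive and strictly convex. Comparing its minimizer \(b\) with zero gives \(\|Xb\|_1\le CN\), which proves (S2) for some \(r\).

For any \(\|b\|\le r+1\), the mean squared residual is bounded. So at most \(\theta N/2\) residuals exceed a constant \(C_1\) in absolute value. On \([-C_1,C_1]\), \(\rho''\) is bounded below by a positive constant. By \eqref{eq:restricted}, the derivative of \(\cE_{S_0}\) at \(b\) is then bounded below by a positive multiple of \(I\), provided \(|S\setminus S_0|\le\theta N/2\). Integrating along segments gives (S3).
\end{proof}

\subsection{The effect of one observation}

Let \(S\) be regular and \(B=B(S)\). Let \(u_j\), \(\Phi_j\) and \(\Psi_j\) be the value, the Jacobian and the second derivative of \(\phi(\cdot,y_j)\) at \(B^\top x_j\). For \(T\times T\) matrices \(Y_j\), let \(\cD[Y]\) be the operator
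\[
\cD[Y](E)=\frac1n\sum_jx_j\,(Y_jE^\top x_j)^\top,\qquad E\in\R^{p\times T}.
\]
Write \(\|\cdot\|_*\) and \(\|\cdot\|_{\rm HS}\) for the nuclear and Hilbert--Schmidt norms. By (S1),
\begin{equation}
\label{eq:Dnorms}
\|\cD[Y]\|_*\le C\sum_j|Y_j|,\qquad\|\cD[Y]\|_{\rm HS}^2\le C\sum_j|Y_j|^2 .
\end{equation}

The Jacobian of \(\cE_S\) at \(B\) is \(\cJ=\Lambda+\cD[\Phi]\). By (S3), its inverse \(\cQ\) satisfies \(\|\cQ\|_\op\le\kappa\). Define
\[
A=\cQ^*\nabla h(B),\qquad a_j=A^\top x_j,\qquad
\cH=\nabla^2h(B)-\cD[a\cdot\Psi],\qquad\cK=\cQ^*\cH\cQ,
\]
where \((a\cdot\Psi)_j\) is the matrix of the bilinear form \(a_j^\top\Psi_j[\cdot,\cdot]\). From \eqref{eq:op} and \eqref{eq:Dnorms},
\begin{equation}
\label{eq:sizes}
\|A\|\le C,\qquad\sum_j|a_j|^2\le Cn,\qquad\|\cH\|_{\rm HS}^2\le Cn,\qquad\|\cK\|_*\le Cn .
\end{equation}

For an operator \(\mathcal A\) on \(\R^{p\times T}\), its \emph{contraction} at \(x\) is the \(T\times T\) matrix \([\mathcal A]_x\) defined by
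\[
v^\top[\mathcal A]_x\,v'=\frac1n\langle xv^\top,\mathcal A(xv'^\top)\rangle,\qquad v,v'\in\R^T .
\]
The matrix \(W\) in \eqref{eq:correction} is \([\cQ]_x\). For deterministic \(E\) and \(\mathcal A\), Assumption~\ref{as:design} and the singular value decomposition of \(\mathcal A\) give
\begin{equation}
\label{eq:forms}
\|E^\top x\|_{L^q(P)}\le C_q\|E\|,\qquad\|[\mathcal A]_x\|_{L^q(P)}\le C_q\|\mathcal A\|_*/n,\qquad q\ge1 .
\end{equation}

Now let \(S=Z_{[N]}\), and let \(z=(x,y)\) be an independent observation. We write \(Y=O_L(s_n)\) if, for every \(q\), the variable \(Y\,\mathbf 1\{S\text{ and }S+z\text{ are regular}\}\) has \(L^q\) norm at most \(C_qs_n\), uniformly in \(N\) and in the index \(j\). Such bounds can be added and multiplied. A superscript \(+\) refers to the sample \(S+z\).

\begin{lemma}[Corrected fitted values]
\label{lem:expansion}
Let \(N\) be admissible, and let \(u=\phi(B^{+\top}x,y)\). If \(S\) and \(S+z\) are regular, then
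\begin{align}
u&=\phi\bigl(B^\top x-[\cQ]_x\,u+e_1,\;y\bigr),\label{eq:closed}\\
\eta(z;S)&=-u^\top A^\top x+\tfrac12u^\top[\cK]_x\,u+e_2,\label{eq:eta}
\end{align}
where \(e_1\) and \(e_2\) are \(O_L(n^{-1/2})\). Moreover \(u=O_L(1)\), and all moments of \((|u_j|+|a_j|)\mathbf 1\{S\text{ is regular}\}\) are bounded.
\end{lemma}

\begin{proof}
Set \(\Delta=B^+-B\) and \(d_j=\Delta^\top x_j\). Sums over \(j\) run over \(S\).

\medskip\noindent\textbf{Size of the perturbation.}
We have \(\cE_{S+z}(B^+)=0\) and \(\cE_{S+z}(B)=x\,\phi(B^\top x,y)^\top/n\). Since \(B\) is independent of \(z\), \eqref{eq:forms} gives \(\phi(B^\top x,y)=O_L(1)\). Also \(\|x\|\le C\sqrt n\) by (S1). Property (S3) for \(S+z\) gives \(\|\Delta\|=O_L(n^{-1/2})\). It follows that \(B^{+\top}x=O_L(1)\) and \(u=O_L(1)\).

\medskip\noindent\textbf{Linear response.}
Put \(\tilde\Delta=-\cQ(xu^\top)/n\) and \(\tilde d_j=\tilde\Delta^\top x_j\), so that \(\|\tilde\Delta\|=O_L(n^{-1/2})\). We can write \(\tilde d_j=U_j(x)u\), where \(U_j(x)\) is a \(T\times T\) matrix. Each of its entries is a linear form in \(x\) whose coefficient vector depends only on \(S\) and has norm at most \(C\|x_j\|/n\le Cn^{-1/2}\). Thus, for every regular \(S\),
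\begin{equation}
\label{eq:Uj}
\|U_j\|_{L^q(P)}\le C_qn^{-1/2},\qquad\text{and so}\qquad\tilde d_j=O_L(n^{-1/2}).
\end{equation}
Note that \(\cE_S(B^+)=-xu^\top/n=\cJ\tilde\Delta\). A Taylor expansion of \(\cE_S\) at \(B\) and \eqref{eq:op} give
\[
\|\cE_S(B+\tilde\Delta)-\cE_S(B^+)\|\le C\Bigl(\frac1n\sum_j|\tilde d_j|^4\Bigr)^{1/2}=O_L(n^{-1}).
\]
On the event \(\|\tilde\Delta\|\le1\) we may apply (S3) for \(S\). This event fails, with both samples regular, with probability at most \(C_Dn^{-D}\) for every \(D\). Its complement is therefore negligible by H\"older's inequality. We obtain
\begin{equation}
\label{eq:linear}
\|\Delta-\tilde\Delta\|=O_L(n^{-1}),\qquad\sum_j|d_j-\tilde d_j|^2=O_L(n^{-1}),\qquad d_j=O_L(n^{-1/2}).
\end{equation}
Since \(\tilde\Delta^\top x=-[\cQ]_xu\), equation \eqref{eq:closed} holds with \(e_1=(\Delta-\tilde\Delta)^\top x=O_L(n^{-1/2})\).

\medskip\noindent\textbf{Moments of \(u_j\) and \(a_j\).}
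The definition of \(A\) gives
\[
(\cJ^{+})^*(A^+-A)=\nabla h(B^+)-\nabla h(B)-(\cJ^+-\cJ)^*A .
\]
Using \(|\Phi_j^+-\Phi_j|\le C|d_j|\) and \eqref{eq:op},
\[
\|A^+-A\|\le C\|\Delta\|+Cn^{-1/2}\Bigl\{|A^\top x|+\Bigl(\sum_j|d_j|^2|a_j|^2\Bigr)^{1/2}\Bigr\}.
\]
The vectors \(a_j\) depend only on \(S\) and satisfy \(\sum_j|a_j|^2\le Cn\). Minkowski's inequality conditionally on \(S\) and \eqref{eq:Uj} give \(\sum_j|U_j(x)|^2|a_j|^2=O_L(1)\). By \eqref{eq:linear}, also \(\sum_j|d_j-\tilde d_j|^2|a_j|^2=O_L(1)\). Hence \(\|A^+-A\|=O_L(n^{-1/2})\) and \(A^{+\top}x=O_L(1)\).

Everything so far also holds for samples of size \(N-1\). Apply it with \(S\setminus\{Z_j\}\) in place of \(S\) and \(Z_j\) in place of \(z\). This bounds all moments of \(u_j\) and \(a_j\) on the event that \(S\) and \(S\setminus\{Z_j\}\) are both regular. If only \(S\) is regular, then \(|u_j|+|a_j|\le|\phi(0,y_j)|+C\sqrt n\), and this event is negligible by Lemma~\ref{lem:regular}.

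\medskip\noindent\textbf{Second-order expansion.}
Let \(r_j=\phi(B^{+\top}x_j,y_j)-u_j-\Phi_jd_j\), so that \(r_j=\frac12\Psi_j[d_j,d_j]+O(|d_j|^3)\). Subtracting the two estimating equations gives \(n\cJ\Delta=-xu^\top-\sum_jx_jr_j^\top\). Therefore
\[
n\langle\nabla h(B),\Delta\rangle=n\langle A,\cJ\Delta\rangle=-u^\top A^\top x-\sum_ja_j^\top r_j .
\]
Expand \(h\) to second order, and replace \((\Delta,d_j)\) by \((\tilde\Delta,\tilde d_j)\) in the quadratic terms. This gives \(\eta=-u^\top A^\top x+\frac n2\langle\tilde\Delta,\cH\tilde\Delta\rangle+e_2\), where \(|e_2|\) is at most a constant times
\[
n\|\Delta\|^3+n\|\Delta-\tilde\Delta\|(\|\Delta\|+\|\tilde\Delta\|)+\sum_j|a_j||d_j|^3+\sum_j|d_j-\tilde d_j|\,|a_j|(|d_j|+|\tilde d_j|).
\]
Each term is \(O_L(n^{-1/2})\). For the last one, use Cauchy--Schwarz and \eqref{eq:linear}. Finally, \(n\langle\tilde\Delta,\cH\tilde\Delta\rangle=u^\top[\cK]_xu\), which proves \eqref{eq:eta}.
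\end{proof}

\subsection{Robustness of the contractions}

Up to small errors, Lemma~\ref{lem:expansion} expresses the sensitivity curve through \((B,A,\cQ,\cK)\). The next lemma is deterministic. For regular \(S\), set \(\tau(S)=1+n^{-1}\sum_{S}(|u_j|^4+|a_j|^4)\).

\begin{lemma}
\label{lem:contractions}
Let \(S,S'\) be regular samples of size at most \(n\), with \(\delta=d(S,S')/n\le1/\kappa\). With primes referring to \(S'\),
\[
\|B-B'\|+\|A-A'\|+\frac{\|\cQ-\cQ'\|_*}n+\frac{\|\cK-\cK'\|_*}n\le C\{\tau(S)+\tau(S')\}^{C}\delta^{1/8}.
\]
\end{lemma}

\begin{proof}
In this proof, \(\lesssim\) hides a factor \(C\{\tau(S)+\tau(S')\}^C\). Let \(S_0=S\cap S'\). Then \(\cE_{S_0}(B)=-n^{-1}\sum_{S\setminus S_0}x_ju_j^\top\). By \eqref{eq:op} and Cauchy--Schwarz, its norm is \(\lesssim\delta^{1/4}\). The same holds for \(\cE_{S_0}(B')\). So (S3) gives \(\|B-B'\|\lesssim\delta^{1/4}\).

Let \(\omega_j=\min\{1,|(B-B')^\top x_j|\}\) on \(S_0\), and let \(\omega_j=1\) on the symmetric difference. On \(S_0\) we have \(|\Phi_j-\Phi_j'|+|\Psi_j-\Psi_j'|\le C\omega_j\). By \eqref{eq:op}, Cauchy--Schwarz and \(\omega_j\le1\),
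\begin{equation}
\label{eq:omega}
\frac1n\sum_{S\cup S'}\omega_j^2\lesssim\delta^{1/2},\qquad
\frac1n\sum_S\omega_j^2|a_j|^2+\frac1n\sum_{S'}\omega_j^2|a_j'|^2\lesssim\delta^{1/4}.
\end{equation}
By \eqref{eq:Dnorms}, \(\|\cJ-\cJ'\|_*\le C\sum_j\omega_j\). Since \(\cQ-\cQ'=\cQ(\cJ'-\cJ)\cQ'\) and \(\|\cQ-\cQ'\|_\op\le2\kappa\),
\begin{equation}
\label{eq:Qdiff}
\|\cQ-\cQ'\|_*+\|\cQ-\cQ'\|_{\rm HS}^2\lesssim n\delta^{1/4}.
\end{equation}

Let \(\cJ_0\) be the Jacobian of \(\cE_{S_0}\) at \(B\). By (S3), \(\|\cJ_0^{-1}\|_\op\le\kappa\). We have
\[
\cJ_0^*(A-A')=\nabla h(B)-\nabla h(B')-(\cJ-\cJ_0)^*A+(\cJ'-\cJ_0)^*A'.
\]
The last two terms have the form \(n^{-1}\sum_jx_jv_j^\top\). In the first, \(j\) runs over \(S\) and \(|v_j|\le C\omega_j|a_j|\). In the second, \(j\) runs over \(S'\) and \(|v_j|\le C\omega_j|a_j'|\). By \eqref{eq:op} and \eqref{eq:omega}, \(\|A-A'\|\lesssim\delta^{1/8}\).

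Next, \eqref{eq:Dnorms} and the bound on the third derivative of \(h\) give
\[
\frac{\|\cH-\cH'\|_*}n\le C\|B-B'\|+\frac Cn\Bigl(\sum_{S_0}|a_j-a_j'|+\sum_S\omega_j|a_j|+\sum_{S'}\omega_j|a_j'|\Bigr)\lesssim\delta^{1/8}.
\]
Finally,
\[
\cK-\cK'=(\cQ-\cQ')^*\cH\cQ+\cQ'^*\cH(\cQ-\cQ')+\cQ'^*(\cH-\cH')\cQ'.
\]
The first two terms have nuclear norm at most \(C\|\cQ-\cQ'\|_{\rm HS}\|\cH\|_{\rm HS}\lesssim n\delta^{1/8}\), by \eqref{eq:sizes} and \eqref{eq:Qdiff}. The third has nuclear norm at most \(C\|\cH-\cH'\|_*\lesssim n\delta^{1/8}\).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:regression}}

Centering increases an \(L^q(P)\) norm by at most a factor of two, so it suffices to verify Assumption~\ref{as:robust} for \(\eta\). For regular \(S\), regard \(u,e_1,e_2\) as functions of \(z\), equal to zero when \(S+z\) is not regular. Set
\[
\Xi_0(S)=\tau(S)+\|u\|_{L^{24}(P)}+\sqrt n\,\bigl\||e_1|+|e_2|\bigr\|_{L^{24}(P)}+n^4P\{z:S+z\text{ is not regular}\}^{1/6}.
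\]
For other samples, set \(\Xi_0(S)=n^4\). By Lemmas~\ref{lem:regular} and~\ref{lem:expansion}, all moments of \(\Xi_0(Z_{[N]})\) are bounded.

Recall that \(|\eta|\le Cn^3\). Together with \eqref{eq:eta}, \eqref{eq:sizes}, \eqref{eq:forms} and H\"older's inequality, this gives \(\|\eta(\cdot;S)\|_{L^6(P)}\le C\,\Xi_0(S)^2\) for every \(S\).

Let \(S\ne S'\), so that \(\delta=d(S,S')/n\ge1/n\). Let \(\lesssim\) now hide a factor \(C\{\Xi_0(S)+\Xi_0(S')\}^C\). We claim that
\begin{equation}
\label{eq:goal}
\|\eta(\cdot;S)-\eta(\cdot;S')\|_{L^2(P)}\lesssim\delta^{1/8}.
\end{equation}
If one sample is not regular, this follows from \(|\eta|\le Cn^3\). If \(\delta>1/\kappa\), it follows from the \(L^6\) bound. Otherwise, let \(\mathcal Z\) be the set of \(z\) for which both \(S+z\) and \(S'+z\) are regular. The complement of \(\mathcal Z\) contributes \(\lesssim n^{-1}\) to \eqref{eq:goal}.

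For \(z\in\mathcal Z\), subtract the two versions of \eqref{eq:closed}. With \(W=[\cQ]_x\) and with \(\bar\Phi\) an average of Jacobians of \(\phi(\cdot,y)\), we get
\[
(I+\bar\Phi W)(u-u')=\bar\Phi\bigl\{(B-B')^\top x-[\cQ-\cQ']_x\,u'+e_1-e_1'\bigr\}.
\]
Here \(|W|\le C\), because \(\|x\|\le C\sqrt n\). In case (a), \(W\) is lower triangular and \(\bar\Phi\) is strictly lower triangular. The matrix \(I+\bar\Phi W\) is then triangular with unit diagonal, and its inverse is bounded. In cases (b) and (c), \(W\) and \(\bar\Phi\) are nonnegative scalars, so the inverse is at most one. By \eqref{eq:forms} and Lemma~\ref{lem:contractions},
\[
\|(u-u')\mathbf 1_{\mathcal Z}\|_{L^{12}(P)}\lesssim\delta^{1/8}+n^{-1/2}.
\]

By \eqref{eq:eta}, on \(\mathcal Z\) the difference \(|\eta(z;S)-\eta(z;S')|\) is at most
\[
|u-u'|\bigl\{|A^\top x|+(|u|+|u'|)\,|[\cK]_x|\bigr\}+|u'|\,|(A-A')^\top x|+|u'|^2\,|[\cK-\cK']_x|+|e_2|+|e_2'| .
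\]
H\"older's inequality, \eqref{eq:sizes}, \eqref{eq:forms} and Lemma~\ref{lem:contractions} show that its \(L^2(P)\) norm on \(\mathcal Z\) is \(\lesssim\delta^{1/8}+n^{-1/2}\). Since \(\delta\ge1/n\), this proves \eqref{eq:goal}. Assumption~\ref{as:robust} therefore holds with \(\Xi=C\,\Xi_0^{C}\) and \(\beta=1/8\). \qed

\subsection{Proof of Corollary~\ref{cor:regression}}

The small-ball condition makes the design of full column rank almost surely, so \(\widehat b(S)\) is unique for all samples used. The error \(\widehat b(S)-b^*\) does not depend on \(b^*\), and neither does \(\hs^2\). We may thus take \(b^*=0\). By Lemma~\ref{lem:regular} and a union bound, with probability tending to one all \((L+1)M+1\) samples used are regular. On this event \(\widehat b(S)=B(S)\) for each of them. It suffices to study \(F(S)=\sqrt n\,v^\top B(S)\).

Reversing the signs of all noise variables preserves the law of the data and maps \(B(S)\) to \(-B(S)\). Hence \(\E F(Z_{[n]})=0\). By Theorem~\ref{thm:regression} and Corollary~\ref{cor:wald}, it remains to show that \(\liminf\sigma_n>0\).

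A density \(f\) with Fisher information at most \(\zeta\) satisfies \(\int(\sqrt{f(\cdot-s)}-\sqrt f\,)^2\le\zeta s^2/4\). So the laws of the full sample under \(b^*=0\) and under \(b^*=tv/\sqrt n\) are at squared Hellinger distance at most \(Ct^2\). For a small constant \(t>0\), their total variation distance is at most \(1/2\). Suppose that \(\sigma_n\to0\) along a subsequence. Then \(\sqrt n\,v^\top\widehat b\) converges in probability to \(0\) under the first law and, by equivariance, to \(t\) under the second. The total variation distance would tend to one, which is a contradiction. \qed

\section{Proof of Theorem~\ref{thm:spectral}}
\label{app:spectral}

By the Helffer--Sj\"ostrand formula \citep[Section~2.2]{davies1995}, \(f(\lambda)=\int(\lambda-\omega)^{-1}\nu(d\omega)\) for real \(\lambda\). Here \(\nu\) is a complex measure on a bounded subset of \(\mathbb C\setminus\R\), and \(\int|\operatorname{Im}\omega|^{-k}\,d|\nu|<\infty\) for every \(k\). Let \(C_\omega\) denote a quantity bounded by \(C|\operatorname{Im}\omega|^{-C}\). By Minkowski's inequality, it suffices to prove the two bounds of Assumption~\ref{as:robust}, with \(\Xi=C_\omega\), for the statistic \(\tr G\), where
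\[
G=G(S)=\Bigl(\frac1n\sum_{S}x_jx_j^\top-\omega I\Bigr)^{-1}.
\]
Condition \eqref{eq:quadratic} extends to complex matrices by separating real and imaginary parts.

Put \(a=x^\top G^2x/n\) and \(b=1+x^\top Gx/n\), and let \(\bar a,\bar b\) be their means over \(x\). The Sherman--Morrison formula gives \(\tr G(S+x)-\tr G(S)=-a/b\). For \(\lambda\ge0\), the imaginary part of \(\omega/(\lambda-\omega)\) equals \(\lambda\operatorname{Im}\omega/|\lambda-\omega|^2\). Hence \(|\omega b|\) and \(|\omega\bar b|\) are at least \(|\operatorname{Im}\omega|\). It follows that \(|b|^{-1}+|\bar b|^{-1}+|\bar a|\le C_\omega\).

By \eqref{eq:quadratic}, both \(a-\bar a\) and \(b-\bar b\) have \(L^6(P)\) norm at most \(C_\omega n^{-1/2}\). The identity
\[
\frac ab-\frac{\bar a}{\bar b}=\frac1b\Bigl\{(a-\bar a)-\frac{\bar a}{\bar b}(b-\bar b)\Bigr\}
\]
then gives \(\|\xi(\cdot;S)\|_{L^6(P)}\le C_\omega\). Replacing the factor \(1/b\) by \(1/\bar b\) changes the right side by at most \(C_\omega/n\) in \(L^3(P)\). Therefore
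\[
\bigl\|\xi(x;S)+n^{-1/2}\{x^\top Y(S)x-\tr(\Sigma Y(S))\}\bigr\|_{L^2(P)}\le C_\omega n^{-1/2},
\qquad Y(S)=\frac{G^2}{\bar b}-\frac{\bar a\,G}{\bar b^2}.
\]

Let \(d=d(S,S')\), with \(1\le d\le2n\). The matrices \(G(S)-G(S')\) and \(G(S)^2-G(S')^2\) have rank at most \(2d\) and operator norm at most \(C_\omega\). Their Frobenius norms are thus at most \(C_\omega\sqrt d\), and \(\bar a,\bar b\) change by at most \(C_\omega d/n\). Consequently \(\|Y(S)-Y(S')\|_{\rm F}\le C_\omega\sqrt d\). Applying \eqref{eq:quadratic} to \(Y(S)-Y(S')\) gives
\[
\|\xi(\cdot;S)-\xi(\cdot;S')\|_{L^2(P)}\le C_\omega\sqrt{d/n},
\]
which is the required bound with \(\beta=1/2\). \qed

\end{document}
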